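# The sharp moment condition in the Choquet–Deny theorem for nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guivarc'h proved in 1973 that an adapted random walk on a nilpotent group has only constant bounded continuous harmonic functions, provided it has a moment of some positive order. Bénard and Frisch recently showed that this hypothesis cannot simply be dropped. We prove that a finite logarithmic moment suffices. We also prove that this is sharp: on every connected nilpotent Lie group where the unrestricted theorem fails, it fails for a measure with finite $\log^p$-moments for all $p<1$. In step three we find the exact tail threshold. The theorem holds when $\mu(|g|>R)=o(\log\log R\cdot\log\log\log R/\log R)$, and becomes false when $o$ is replaced by $O$.

## 1. Introduction

Throughout, $G$ is a compactly generated, second countable, locally compact nilpotent group. A probability measure $\mu$ on $G$ is *adapted* if its support generates a dense subgroup. A bounded Borel function $f$ is *harmonic* if
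$$f(x)=\int f(xg)\,d\mu(g)\qquad\text{for all }x\in G.$$
We call $\mu$ *Liouville* if every bounded continuous harmonic function is constant. No regularity of $\mu$ is assumed.

Fix a compact symmetric generating neighbourhood $K$ of the identity $e$, and let $|g|$ be the associated word length. Put
$$\ell(g)=\log(3+|g|),\qquad T(t)=\mu\{g:\ell(g)>t\}.$$
Changing $K$ changes $\ell$ by a bounded amount, which affects none of the statements below.

### Previous results

Every adapted measure is Liouville when $G$ is abelian (Choquet–Deny [4]) or discrete (Dynkin–Malyutov [6]). So is every adapted measure that has a nonsingular convolution power (Azencott [1]; see also [9]). Furstenberg asked whether the same holds for all adapted measures on nilpotent Lie groups.

Guivarc'h [8] proved this in step at most two. In arbitrary step he proved it under the condition
$$\int |g|^\alpha\,d\mu(g)<\infty\quad\text{for some }\alpha>0. \tag{1}$$
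To my knowledge, (1) has remained the weakest known sufficient moment condition. Bénard and Breuillard [2] gave another proof for Lie groups under a stronger moment assumption. Raugi's argument for removing (1) [15] has a gap [9].

In 2026 Bénard and Frisch [3] answered Furstenberg's question negatively. They showed that a connected nilpotent Lie group carries an adapted non-Liouville measure if and only if $[G,[G,G]]$ is not relatively compact, and that the measure can then be chosen symmetric. Their theorem gives no bound on its tail.

These results leave open which moment condition the Choquet–Deny theorem really requires.

### New results

**Theorem A.** *An adapted measure $\mu$ on $G$ is Liouville in each of the following cases.*

*(a) Either $\liminf_{t\to\infty}tT(t)<\infty$, or $T(t)=O(t^{-1}\log\log t)$. This includes all measures with $\int\log(1+|g|)\,d\mu(g)<\infty$.*

*(b) The group $G$ has step at most three, and either $\liminf_{t\to\infty}tT(t)/\log t<\infty$, or $T(t)=o(t^{-1}\log t\,\log\log t)$.*

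**Theorem B.** *Let $G$ be a connected nilpotent Lie group such that $[G,[G,G]]$ is not relatively compact. Then $G$ carries a symmetric adapted non-Liouville measure with*
$$T(t)=O(t^{-1}\log t\,\log\log t).$$

Call a condition *sufficient* if every adapted measure satisfying it is Liouville.

**Corollary C.** *Let $G$ be as in Theorem B.*

1. *For $p>0$, the condition $\int\ell^p\,d\mu<\infty$ is sufficient if and only if $p\ge1$.*
2. *If $G$ has step three, the condition $\int\ell\,(\log\ell)^{-\beta}\,d\mu<\infty$ is sufficient if and only if $\beta\le2$.*
3. *If $G$ has step three, the condition*
$$\mu(|g|>R)=o\!\left(\frac{\log\log R\,\cdot\,\log\log\log R}{\log R}\right)$$
*is sufficient, and the same condition with $O$ in place of $o$ is not.*

By [3], part 1 covers every connected nilpotent Lie group on which any condition is needed. Parts 2 and 3 apply, for example, to the real unitriangular $4\times4$ matrices. In step four and higher, the finer condition in part 2 is sufficient for $\beta\le1$ and insufficient for $\beta>2$. We do not decide the range $1<\beta\le2$ there.

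### Method and credit

Theorem A adapts the separation principle of Kogoj, Pinchover and Polidoro [11] for hypoelliptic equations. They chain a restricted Harnack inequality along a path that closes up modulo the centre of the group. They deduce that extremal solutions do not depend on the central variables, and then induct on the step. A related argument for discrete groups is due to Margulis [13].

For singular measures no pointwise Harnack inequality is available. We replace it by an inequality between probabilities, (5) below, and we replace extremal solutions by martingale limits. Inequality (5) comes from entropy increments, as in [5, 10]. We combine it with the square-summability of martingale increments, as in [14]. The paths that close up modulo the centre are given by Mal'cev's semigroup identities [12].

Theorem B uses records of a heavy-tailed walk, as in [7], and a fractal measure whose fine structure is magnified by conjugation, as in [3]. To reach the critical tail, we choose the fractal at random and use a small-ball estimate for polynomials.

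## 2. Proof of Theorem A

Left convolution with a function in $C_c(G)$ preserves harmonicity. It produces functions satisfying
$$\sup_x|f(ux)-f(x)|\to0\qquad(u\to e).$$
Let $\mathcal H$ be the space of bounded real harmonic functions with this continuity property. It is invariant under left translations. By using an approximate identity, it suffices to show that $\mathcal H$ consists of constants.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and set
$$M_0=0,\qquad M_n=\max_{i\le n}\ell(g_i).$$

### 2.1. The largest step

**Lemma 1.** *Almost surely,*
$$\liminf_n\frac{M_n}{n}<\infty\ \text{ in case (a)},\qquad \liminf_n\frac{M_n}{n\log n}=0\ \text{ in case (b)}. \tag{2}$$

*Proof.* Let $b_n\to\infty$. We claim that almost surely $M_n\le b_n$ infinitely often, under either of two assumptions.

First suppose that $\liminf nT(b_n)<\infty$. Then $\mathbb P(M_n\le b_n)=(1-T(b_n))^n$ is bounded below along a subsequence. So $M_n\le b_n$ infinitely often with positive probability. Since $b_n\to\infty$, this is a tail event, and it has probability one.

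Next suppose that $nT(b_n)\le\frac14\log\log n$ for large $n$. Put $n_k=k^{2k}$. The events
$$\{\ell(g_i)\le b_{n_k}\text{ for all }n_{k-1}<i\le n_k\}$$
are independent. For large $k$ their probabilities are at least $\exp(-2n_kT(b_{n_k}))\ge(2k\log k)^{-1/2}$, so infinitely many of them occur. On the other hand,
$$\mathbb P(M_{n_{k-1}}>b_{n_k})\le n_{k-1}T(b_{n_k})\le k^{-2}\log(2k\log k)$$
is summable. This proves the claim.

In case (a), apply the claim to $b_n=An$ with $A$ large. In case (b), apply it to $b_n=\varepsilon n\log n$ for each rational $\varepsilon>0$. For the first alternative in (b), note that the least $n$ with $b_n\ge t$ is $O_\varepsilon(t/\log t)$. ∎

From now on we use only (2), together with the bound on the step in case (b).

### 2.2. A separation principle

A *word* in the letters $x_1,\dots,x_q$ is a finite, possibly empty, string $W=x_{i_1}\cdots x_{i_r}$, with no inverses. For $\omega\in G^q$ write $W(\omega)=\omega_{i_1}\cdots\omega_{i_r}$. A word is *linear* if no letter is repeated.

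In case (a), call every word *admissible*. In case (b), call a word admissible if it is a concatenation of two linear words.

**Proposition 2.** *Assume (2). Let $U,V$ be admissible words such that $z(\omega)=U(\omega)V(\omega)^{-1}$ is central for every $\omega\in G^q$. Then*
$$f(z(\omega^0)x)=f(x)\qquad\text{for all }f\in\mathcal H,\ x\in G,\ \omega^0\in(\operatorname{supp}\mu)^q.$$

*Proof.* Fix $f$ and $\omega^0$, and put $z_0=z(\omega^0)$. Let $r\ge1$ bound the lengths of $U$ and $V$.

The group $G$ is unimodular and has polynomial growth [8]. Thus its Haar measure $m$, normalized by $m(K)=1$, satisfies $m(K^n)\le Cn^C$ for some $C$. Let $X_0$ be uniform on $K$ and independent of the $g_i$, and put $X_n=X_0g_1\cdots g_n$.

The function $F(x)=(f(x),f(z_0x))$ is harmonic, so $F(X_n)$ is a bounded martingale. Hence
$$\sum_{i\ge1}\mathbb E\|F(X_i)-F(X_{i-1})\|^2<\infty, \tag{3}$$
and $\Delta_n=f(X_n)-f(z_0X_n)$ converges almost surely to a limit $\Delta_\infty$. We shall prove that $\Delta_\infty=0$.

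**Step 1: conditioning on the maxima.** Call $i$ a *record time* if $M_i>M_{i-1}$. The function $\ell$ takes a discrete set of values, and prescribing $M_1,\dots,M_n$ imposes a separate condition on each of $g_1,\dots,g_n$. Therefore, given the whole sequence $(M_n)$, the variables $X_0,g_1,g_2,\dots$ are still independent. The conditional law of $g_i$ is $\mu(\,\cdot\mid\ell=M_i)$ at a record time, and $\mu(\,\cdot\mid\ell\le M_i)$ at any other time.

Write $\mathbb P'$ and $\mathbb E'$ for conditional probability and expectation given $(M_n)$. Almost every sequence $(M_n)$ has the following properties.

- It satisfies (2), and $\mu(\ell\le M_n)\to1$.
- There are $o(N)$ record times up to $N$. Indeed, $i$ is a record time with probability at most $1/i$. So the reciprocals of the record times have a finite sum, and Kronecker's lemma applies.
- The numbers $\delta_i=\mathbb E'\|F(X_i)-F(X_{i-1})\|^2$ have a finite sum $\mathcal E$, by (3).
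- $\Delta_n\to\Delta_\infty$ holds $\mathbb P'$-almost surely.

Fix such a sequence and work under $\mathbb P'$. We will not use any martingale property under $\mathbb P'$.

**Step 2: choosing a time window.** The variable $X_n$ has a density $p_n\le1$, supported in the ball of radius $1+ne^{M_n}$. Its entropy $H_n=-\int p_n\log p_n\,dm$ therefore satisfies
$$0\le H_n\le C'(M_n+\log n)\qquad(n\ge1).$$

We use the following identity. Suppose that $X$ has density $p$, that $\omega$ is independent of $X$, and that $Y=Xa(\omega)$ has density $p'$, where $a$ is a measurable $G$-valued map. Suppose both entropies are finite. The law of $(Y,\omega)$ has density $p(ya(\omega)^{-1})/p'(y)$ with respect to the product of its marginals. Its relative entropy is thus
$$D\big(\operatorname{law}(Y,\omega)\,\big\|\,\operatorname{law}(Y)\otimes\operatorname{law}(\omega)\big)=H(p')-H(p). \tag{4}$$
In particular, $H_n$ is nondecreasing.

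Let $N\to\infty$ along a sequence realizing the lower limit in (2), and put $h=12rH_N/N$. Then
$$h=O(1)\ \text{ in case (a)},\qquad h=o(\log N)\ \text{ in case (b)}.$$

For large $N$, the interval $(N/2,N]$ contains at least $N/(3r)$ disjoint integer intervals $(n,n+r]$. At most $N/(12r)$ of them have $H_{n+r}-H_n>h$. At most $N/(12r)$ have $\sum_{n<i\le n+r}\delta_i>12r\mathcal E/N$. Only $o(N)$ contain a record time. So we can choose $n=n(N)\ge N/2$ such that $(n,n+r]$ contains no record time and
$$H_{n+r}-H_n\le h,\qquad \sum_{n<i\le n+r}\delta_i\le\frac{12r\mathcal E}{N}.$$
All steps in this window have the same law $\nu=\mu(\,\cdot\mid\ell\le M_n)$. As $N\to\infty$, $\nu\to\mu$ in total variation.

**Step 3: the Harnack chain.** On $G\times G^q$ define
$$Q_j=(p_{n+j}\,m)\otimes\nu^{\otimes q}\quad(0\le j\le r),\qquad \tau_W(y,\omega)=(yW(\omega),\omega).$$
Let $L$ be a linear word of length $l$, with $j+l\le r$. Then $L(\omega)$ has law $\nu^{*l}$, so (4) gives
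$$D\big((\tau_L)_*Q_j\,\|\,Q_{j+l}\big)=H_{n+j+l}-H_{n+j}\le h.$$
For probability measures $P,Q$ and an event $A$, passing to the partition $\{A,A^c\}$ gives $D(P\|Q)\ge P(A)\log(1/Q(A))-\log2$. Consequently
$$Q_j(\tau_L^{-1}A)\le\frac{h+\log2}{\log\big(1/Q_{j+l}(A)\big)}. \tag{5}$$
The right side is read as zero if $Q_{j+l}(A)=0$.

Fix $\varepsilon>0$ and let
$$B_L=\{(y,\omega):\|F(yL(\omega))-F(y)\|>\varepsilon\}.$$
Under $Q_j$, the pair $(y,yL(\omega))$ has the law of $(X_{n+j},X_{n+j+l})$. The Chebyshev and Cauchy–Schwarz inequalities give
$$Q_j(B_L)\le\frac{12r^2\mathcal E}{\varepsilon^2N}. \tag{6}$$

Now let $W\in\{U,V\}$. Write $W=L_1\cdots L_k$ with each $L_i$ linear, and with $k=2$ in case (b). We claim that
$$Q_0\big(\tau_{L_1}^{-1}\cdots\tau_{L_{i-1}}^{-1}B_{L_i}\big)\to0\qquad(1\le i\le k). \tag{7}$$
For $i=1$ this follows from (6).

In case (a), $h$ is bounded. By (5), preimages of events with probability tending to zero then have probability tending to zero. Starting from (6) and applying this $i-1$ times proves (7).

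In case (b), only $i=2$ remains. By (5) and (6), the probability in (7) is at most $(h+\log2)/(\log N-O(1))$, which tends to zero.

Outside the events in (7) we have $\|F(yW(\omega))-F(y)\|\le k\varepsilon$. Since $\varepsilon$ was arbitrary,
$$F(yU(\omega))-F(y)\to0,\qquad F(yV(\omega))-F(y)\to0\qquad\text{in }Q_0\text{-probability}. \tag{8}$$

**Step 4: closing the chain in the centre.** Given $\varepsilon>0$, choose an open neighbourhood $O$ of $\omega^0$ such that
$$\sup_x|f(z(\omega)x)-f(z_0x)|\le\varepsilon\qquad(\omega\in O).$$
Since $z(\omega)$ is central, $yU(\omega)=z(\omega)yV(\omega)$. For $\omega\in O$ it follows that
$$|f(y)-f(z_0y)|\le|f(y)-f(yU(\omega))|+\varepsilon+|f(z_0yV(\omega))-f(z_0y)|.$$
Under $Q_0$, the variables $y$ and $\omega$ are independent. Hence (8) gives
$$\nu^{\otimes q}(O)\,\mathbb P'(|\Delta_{n(N)}|>3\varepsilon)\to0.$$
But $\nu^{\otimes q}(O)\to\mu^{\otimes q}(O)>0$. Therefore $\Delta_\infty=0$ holds $\mathbb P'$-almost surely.

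This is true for almost every sequence $(M_n)$, so $\Delta_\infty=0$ almost surely under the original law. There $\Delta_n$ is a bounded martingale, and so $\Delta_0=0$ almost surely. By continuity, $f(z_0)=f(e)$. Applying this to all left translates of $f$, and using that $z_0$ is central, proves the proposition. ∎

### 2.3. Induction on the step

The trivial group needs no argument. Suppose that $G$ has step $s\ge1$. Let $\Pi$ be the closed subgroup of central elements $z$ such that $f(z\,\cdot)=f$ for all $f\in\mathcal H$.

Define Mal'cev's words by
$$U_1=x_1,\quad V_1=\text{the empty word},\qquad U_{k+1}=U_kx_{k+1}V_k,\quad V_{k+1}=V_kx_{k+1}U_k.$$
Put $c_k=U_kV_k^{-1}$. With the convention $[a,b]=aba^{-1}b^{-1}$, we have
$$c_1=x_1,\qquad c_{k+1}=[c_k,V_kx_{k+1}]. \tag{9}$$
So $c_s$ takes central values.

The words $U_s,V_s$ are admissible. In case (b), this is because they are linear for $s\le2$, while
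$$U_3=(x_1x_2x_3)(x_2x_1),\qquad V_3=(x_2x_1x_3)(x_1x_2).$$
Substituting $e$ for a letter amounts to deleting it, which preserves admissibility. With $S=\operatorname{supp}\mu\cup\{e\}$, Proposition 2 therefore gives $c_s(\omega)\in\Pi$ whenever all $\omega_i\in S$.

Let $Z_0\subset Z_1\subset\cdots$ be the upper central series of $G/\Pi$, starting from the trivial group. Its terms are closed. We show by downward induction on $k$ that the values of $c_k$ at arguments in $S$ project into $Z_{s-k}$. The case $k=s$ has just been proved.

Assume the assertion for $k+1$, and fix $\omega_1,\dots,\omega_k\in S$. By (9), modulo $Z_{s-k-1}$ the element $c_k(\omega)$ commutes with $V_k(\omega)x$ for every $x\in S$. Taking $x=e$ shows that it commutes with $V_k(\omega)$, and hence with every $x\in S$. Since $\mu$ is adapted, it projects into $Z_{s-k}$.

For $k=1$, we find that $S$ projects into $Z_{s-1}$. Thus $G/\Pi$ has step at most $s-1$.

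Every $f\in\mathcal H$ descends to $G/\Pi$, where it is harmonic for the image of $\mu$. This image is adapted. It also satisfies (2), because projection does not increase word length when we use the image of $K$. By induction $f$ is constant. This proves Theorem A. ∎

## 3. Proof of Theorem B

Until §3.5, assume that $G$ is simply connected and has step exactly three. Identify $G$ with its Lie algebra $\mathbb R^d$ through the exponential map, and let $\|\cdot\|$ be the maximum norm. Since $x=(x/k)^k$ for every integer $k\ge1$, we have $|x|\le C(1+\|x\|)$.

### 3.1. Two lemmas on polynomials

A *simple word* is a possibly empty string $y_1^{\pm1}\cdots y_n^{\pm1}$ in distinct $G$-valued variables. Two simple words $W,W'$ may share variables. By the Baker–Campbell–Hausdorff formula, $WW'^{-1}$ is a polynomial map of degree at most three in the coordinates of the variables.

A monomial involves at most three of the $G$-valued variables, and its coefficient is unchanged when all the others are set equal to $e$. Up to renaming, there are only finitely many pairs of simple words in three variables. So all coefficients belong to a fixed finite set. This gives constants $c_0,C_0>0$, depending only on $G$ and the coordinates, with the following properties.

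**(P1)** Every nonzero coefficient of a coordinate of $WW'^{-1}$ has absolute value at least $c_0$.

**(P2)** If $N,R\ge1$, $n\le2N$, and all $x_i,x_i'$ have norm at most $R$, then
$$\|x_1\cdots x_n\|\le C_0N^3R^3,\qquad \|x_1\cdots x_n-x_1'\cdots x_n'\|\le C_0N^3R^2\max_i\|x_i-x_i'\|.$$

**Lemma 3.** *Let $W,W'$ be simple words, and let $\mathcal T$ be a set of variables. If the map $WW'^{-1}$ depends on no variable in $\mathcal T$, then $W=uv$ and $W'=u'v$ as strings, where $u,u'$ contain no variable in $\mathcal T$.*

*Proof.* Suppose $y\in\mathcal T$ occurs in one of the words. Set all other variables equal to $e$. Since $G$ is torsion-free, $y$ must occur in both words, with the same sign $\sigma$. Write $W=ay^\sigma b$ and $W'=a'y^\sigma b'$. Then
$$WW'^{-1}=a\,y^\sigma(bb'^{-1})y^{-\sigma}a'^{-1},$$
and $a,a',b,b'$ do not contain $y$. Independence of $y$ means that $bb'^{-1}$ is always central. So $b$ and $b'$ define the same map on $G/Z(G)$.

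This quotient is torsion-free and nonabelian. Keeping one variable at a time shows that $b$ and $b'$ contain the same variables with the same signs. Keeping two at a time shows that these occur in the same order. Hence $b=b'$ as strings.

Thus every occurrence of a variable in $\mathcal T$ lies in the longest common suffix of $W$ and $W'$. Take $v$ to be that suffix. ∎

**Lemma 4.** *Let $t_1,\dots,t_n$ be independent and uniform on intervals of lengths $\rho_1,\dots,\rho_n$. Let $P$ be a nonzero real polynomial with lexicographically leading term $c\,t_1^{d_1}\cdots t_n^{d_n}$. For every $\theta>0$,*
$$|P(t)|\ge|c|\prod_i(\theta\rho_i)^{d_i}$$
*outside an event of probability at most $2\theta\sum_id_i$.*

*Proof.* Let $P_1(t_2,\dots,t_n)$ be the coefficient of $t_1^{d_1}$. Fix $t_2,\dots,t_n$ with $P_1\ne0$. Then $|P|=|P_1|\prod_{j=1}^{d_1}|t_1-\zeta_j|$ for some complex numbers $\zeta_j$. Each factor $|t_1-\zeta_j|$ is smaller than $\theta\rho_1$ with probability at most $2\theta$. Now apply induction on $n$ to $P_1$. ∎

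### 3.2. Random Cantor sets

For $k\ge1$ put
$$N_k=16^k,\qquad \varepsilon_k=\exp(-Dk\,16^k),\qquad R_k=\varepsilon_k^{-7}.$$
Choose $D\ge15$ so large that
$$8C_0N_k^3\varepsilon_k\le1\quad\text{and}\quad3\varepsilon_k\le c_0\qquad\text{for all }k. \tag{10}$$
Note that $\varepsilon_{k+1}\le\varepsilon_k^{16}$ and $\sum_k\varepsilon_k<1/2$.

Let $\mathcal A=\{1,\dots,512\}$. The set of *labels of depth $k$* is
$$\Lambda_k=\{(j,a):1\le j\le k,\ a\in\mathcal A^k\}.$$
We call $j$ the *type* of the label. Write $a|i$ for the first $i$ entries of a sequence $a$.

For all labels $\lambda$ of all depths, choose independent uniform points $\xi_\lambda\in[0,1]^d$. For $a\in\mathcal A^k$ with $j\le k\le\infty$, define by vector addition
$$y(j,a)=R_j\,\xi_{(j,a|j)}+\sum_{j<i\le k}\varepsilon_i\,\xi_{(j,a|i)}.$$
Then $\|y(j,a)\|\le2R_j$. For infinite $a$ and finite $k\ge j$,
$$\|y(j,a)-y(j,a|k)\|\le2\varepsilon_{k+1}. \tag{11}$$
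If $W$ is a simple word with variables indexed by $\Lambda_k$, let $W(y)$ be its value at the points $y(\lambda)$.

**Lemma 5.** *The points $\xi_\lambda$ can be chosen so that both of the following hold.*

*(i) Let $k\ge1$, and let $W,W'$ be simple words over $\Lambda_k$ of length at most $N_k$. If*
$$\|W(y)W'(y)^{-1}\|<c_0\varepsilon_k^{-2},$$
*then $W=uv$ and $W'=u'v$, where $u,u'$ contain no label of type $k$.*

*(ii) The points $y(j,a)$, for $j\ge1$ and $a\in\mathcal A^{\mathbb N}$, generate a dense subgroup of $G$.*

*Proof.* Fix $k$ and a pair $W,W'$ that has no factorization as in (i). Condition on all $\xi_\lambda$ of depth less than $k$. The scalar coordinates of the points $y(\lambda)$, $\lambda\in\Lambda_k$, are then independent. They are uniform on intervals of length $R_k$ for labels of type $k$, and of length $\varepsilon_k$ for the other labels.

By Lemma 3, some coordinate $P$ of $WW'^{-1}$ depends on a scalar variable of type $k$. Put that variable first in the lexicographic order. The leading monomial of $P$ then contains it, and has at most two further factors. By (P1) and Lemma 4 with $\theta=\varepsilon_k$,
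$$|P|\ge c_0(\varepsilon_kR_k)(\varepsilon_k^2)^2=c_0\varepsilon_k^{-2}$$
outside an event of probability at most $6\varepsilon_k$.

The number of pairs $W,W'$ is at most
$$(2k\,512^k+1)^{2N_k}\le\exp(14k\,16^k).$$
Hence (i) fails with probability at most $\sum_k6\exp(-k\,16^k)<1$.

We now show that (ii) holds almost surely. Write $G_2=[G,G]$, $G_3=[G,G_2]$ and $G/G_2\cong\mathbb R^{d'}$. Fix an infinite sequence $a$. The points $y(j,a)$, $1\le j\le d'+1$, are independent and have absolutely continuous laws. By Kronecker's theorem, their images almost surely generate a dense subgroup of $\mathbb R^{d'}$.

Any closed subgroup $H$ with dense image in $G/G_2$ equals $G$. Indeed, a triple commutator depends only on the images of its arguments in $G/G_2$, and does so continuously. Hence $H\supset G_3$. The same argument for commutators in $G/G_3$ gives $H\supset G_2$. Then $H/G_2$ is closed and dense. ∎

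Fix a choice of the points $\xi_\lambda$ as in Lemma 5.

### 3.3. The measure

Let $j$ be a random positive integer with
$$\mathbb P(j=k)=32\cdot16^{-k}\log k\qquad(k\ge2).$$
These probabilities sum to less than one, and we give the remaining mass to $j=1$. Independently choose $a$ from the uniform product measure on $\mathcal A^{\mathbb N}$, and choose a uniform sign $\sigma$. Let $\mu$ be the law of $y(j,a)^\sigma$.

This measure is symmetric. Since $a\mapsto y(j,a)$ is continuous, its support contains all the points in Lemma 5(ii). So it is adapted.

A step of type $k$ has $\ell\le Ck\,16^k$. For large $t$, let $k$ be the least integer with $Ck\,16^k>t$. Then $k=O(\log t)$ and $16^{-k}<Ck/t$. Therefore
$$T(t)\le\mathbb P(j\ge k)=O(16^{-k}\log k)=O(t^{-1}\log t\,\log\log t). \tag{12}$$

### 3.4. A nonconstant harmonic function

Let $(j_i,a_i,\sigma_i)_{i\ge1}$ be independent copies of $(j,a,\sigma)$, and put $g_i=y(j_i,a_i)^{\sigma_i}$. Call this sequence *good* if, for every $k\ge k_0$:

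- the strings $a_1|k,\dots,a_{N_k}|k$ are distinct;
- some $i\le N_k$ has $j_i=k+1$.

For a given $k$, these conditions fail with probabilities at most $N_k^2/512^k=2^{-k}$ and $(k+1)^{-2}$, respectively. Fix $k_0$ so large that the sequence is good with probability at least $3/4$.

Suppose $k\ge k_0$, and consider an initial segment of a good sequence whose types are all at most $k$. By the second condition, its length is less than $N_k$. By the first, replacing each $a_i$ by $a_i|k$ turns it into a simple word over $\Lambda_k$. We call this word its *$k$-truncation*.

Let $\mathcal W\subset G$ be the set of all products $g_1\cdots g_n$, $n\ge0$, along all good sequences. Put $\eta=\varepsilon_{k_0}$.

**Lemma 6.** *If $w,w'\in\mathcal W$ and $\|ww'^{-1}\|\le\eta^{-30}$, then $\|ww'^{-1}\|\le\eta^{-22}+1$.*

*Proof.* We first describe a reduction that applies whenever $\|ww'^{-1}\|\le\eta^{-30}+1$. Represent $w,w'$ by initial segments of good sequences. Suppose that the largest type $k$ occurring in either segment exceeds $k_0$, and let $W,W'$ be their $k$-truncations. By (P2), (10) and (11),
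$$\|ww'^{-1}-W(y)W'(y)^{-1}\|\le8C_0N_k^3\varepsilon_k^{-14}\varepsilon_{k+1}\le\varepsilon_k. \tag{13}$$
Since $\varepsilon_k\le\eta^{16}$ and $c_0\ge3\eta$, it follows that
$$\|W(y)W'(y)^{-1}\|\le\eta^{-30}+2<3\eta^{-31}\le c_0\varepsilon_k^{-2}.$$
By Lemma 5(i), $W=uv$ and $W'=u'v$, where $u,u'$ contain only types less than $k$. In particular $W(y)W'(y)^{-1}=u(y)u'(y)^{-1}$.

Let $w_1,w_1'\in\mathcal W$ be the products of the shorter initial segments corresponding to $u,u'$. Estimate (13) also applies to them, so
$$\|ww'^{-1}-w_1w_1'^{-1}\|\le2\varepsilon_k.$$

Now start from the pair in the statement and repeat this reduction. The largest type strictly decreases each time. The accumulated error is therefore at most $2\sum_k\varepsilon_k<1$, so the reduction remains applicable.

We end with two segments whose types are at most $k_0$, and whose lengths are thus less than $N_{k_0}$. By (P2) and (10), their products $w_*,w_*'$ satisfy
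$$\|w_*w_*'^{-1}\|\le8C_0N_{k_0}^3\eta^{-21}\le\eta^{-22}.$$
Adding the accumulated error proves the lemma. ∎

Choose $b\in G$ with $\|b\|=\eta^{-25}$. By Lemma 6, $b$ is outside the closure of $\mathcal W\mathcal W^{-1}$. So some open neighbourhood $O$ of $e$ satisfies
$$O^{-1}bO\cap\mathcal W\mathcal W^{-1}=\varnothing.$$
The open set $E=O\mathcal W$ is then disjoint from $bO\mathcal W$. Define
$$f(x)=\mathbb P(xg_1\cdots g_n\in E\text{ for all sufficiently large }n).$$
This function is bounded and Borel. Conditioning on $g_1$ shows that it is harmonic.

Good sequences have probability at least $3/4$. Hence $f\ge3/4$ on $O$, and $f\le1/4$ on $bO$. Left convolution with a continuous probability density supported close to $e$ gives a nonconstant bounded continuous harmonic function. Together with (12), this proves Theorem B for simply connected groups of step three.

### 3.5. The general case

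Let $G$ be as in Theorem B. A connected nilpotent Lie group has a largest compact subgroup. It is a central torus, and the quotient by it is simply connected (see [3, §2.1]). By hypothesis, this quotient has step at least three. Dividing further by the fourth term of its lower central series gives a surjection
$$\pi:G\to\bar G$$
with connected kernel, where $\bar G$ is simply connected of step three.

Carry out the construction above on $\bar G$, and choose a linear right inverse $\iota$ of $d\pi$. Let $\kappa$ be uniform on a compact neighbourhood of $e$ in $\ker\pi$, independently of $(j,a,\sigma)$. Let $\mu$ be the law of
$$\big(\exp(\iota\,y(j,a))\,\kappa\big)^\sigma.$$

This measure is symmetric and projects to the measure constructed on $\bar G$. Harmonic functions pull back under $\pi$, so $\mu$ is not Liouville. A step of type $k$ still has $\ell\le Ck\,16^k$, so (12) holds.

Finally, the closed subgroup generated by $\operatorname{supp}\mu$ contains a neighbourhood of $e$ in $\ker\pi$, and hence all of $\ker\pi$. Its image in $\bar G$ is therefore closed, and it is dense by Lemma 5(ii). So $\mu$ is adapted. ∎

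## 4. Proof of Corollary C

Integration by parts shows that
$$\int\ell\,(\log\ell)^{-\beta}\,d\mu<\infty\quad\Longleftrightarrow\quad\int_3^\infty T(t)(\log t)^{-\beta}\,dt<\infty.$$
Recall that $\int_3^\infty dt/(t\log t)$ diverges.

If $\beta\le1$, finiteness forces $\liminf tT(t)=0$, and Theorem A(a) applies. In particular, $\int\ell^p\,d\mu<\infty$ is sufficient for $p\ge1$. If $\beta\le2$, finiteness forces $\liminf tT(t)/\log t=0$, and Theorem A(b) applies in step three.

For the measure of Theorem B, the integral is finite for every $\beta>2$. Hence that measure also has $\int\ell^p\,d\mu<\infty$ for every $p<1$. This proves parts 1 and 2. Part 3 is Theorems A(b) and B with $t=\log(3+R)$. ∎
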